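# Weyl formulas with optimal remainder for fractional elliptic operators and mixed problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the remainder in the Weyl formula for singular values of Dirichlet realizations of classical elliptic pseudodifferential operators of positive order. No transmission condition is required, and for strongly elliptic operators the underlying open set is arbitrary. The remainder is bounded by the number of states in a boundary layer one wavelength wide, plus the term $O(\lambda^{n-1})$ already present on closed manifolds. In particular it is $O(\lambda^{n-1})$ on Lipschitz domains; for the Laplacian this removes the logarithm from Courant's estimate.

A corresponding estimate is shown for the Krein resolvent difference of a mixed Dirichlet–Robin problem, where in dimension at least three the Robin part of the boundary can be any open set.

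## Introduction

Chapter 1 sets up a class of error operators. In Chapter 2 we count the eigenvalues of semiclassical operators truncated to rough sets, and deduce a Weyl formula with remainder for Dirichlet realizations. Chapter 3 applies the same count to mixed boundary problems.

*Concerning Chapter 2.* Let $P$ be a classical elliptic pseudodifferential operator ($\psi$do) of order $m>0$ on a closed $n$-dimensional manifold $X$. Let $P_{\rm Dir}$ be its Dirichlet realization on an open set $\Omega$, and let $N(\lambda)$ be the number of singular values of $P_{\rm Dir}$ less than $\lambda^m$. Grubb [G15, Th. 2.7] proved that $N(\lambda)=c(P,\Omega)\lambda^n+o(\lambda^n)$ when $\Omega$ is smooth, $P$ has type and factorization index $m/2$, and $P_{\rm Dir}$ has nonempty resolvent set. Put
$$
\Omega_s=\{x\in\Omega\mid \operatorname{dist}(x,X\setminus\Omega)<s\}.
$$
Our main result, Theorem 2.8, is the estimate
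$$
|N(\lambda)-c(P,\Omega)\lambda^n|\le C\big(\lambda^n|\Omega_{1/\lambda}|+\lambda^{n-1}\big),\qquad \lambda\ge1. \tag{0.1}
$$
It holds for the operators of [G15], without the resolvent hypothesis. It also holds for every strongly elliptic $P$, selfadjoint or not, on **every** open set, with $C$ independent of the set. For $(-\Delta)^a$, $a>0$, on an open set of finite measure in $\mathbb R^n$, it takes the form
$$
\big|N(\lambda)-(2\pi)^{-n}\omega_n|\Omega|\lambda^n\big|\le C_{n,a}\,\lambda^n|\Omega_{1/\lambda}|,\qquad\lambda>0, \tag{0.2}
$$
where $\omega_n$ is the volume of the unit ball.

The remainder $O(\lambda^{n-1})$ is due to Hörmander [H68] on closed manifolds, and to Seeley [S78] for the Laplacian on smooth domains. Boundaries of class $C^1$-Dini are treated by Bronstein and Ivrii [BI03, I03]. For fractional Laplacians on smooth domains, Ivrii [I16] obtained this remainder, and a second term under a nonperiodicity condition. For more general fractional-order operators, the leading term was extended to Lipschitz domains and nonsmooth symbols in [G23].

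On Lipschitz domains, the best estimate we know of for the Laplacian itself is Courant's $O(\lambda^{n-1}\log\lambda)$ [C20]. The logarithm is also present in the endpoint case of Lapidus [L91], and in the uniform estimates of Netrusov and Safarov [NS05] and Jiang and Lin [JL25], in the latter even for convex sets. Frank and Larson [FL25] avoid it for Riesz means of positive order, for which they find two terms. Estimate (0.2) removes it for the counting function.

The bounds are optimal up to the constant (Remark 2.10). We do not identify a second term, so Weyl's two-term conjecture is not addressed. Our symbols are smooth and scalar.

The proof uses neither a wave parametrix nor a Tauberian theorem. We deform the energy surface in phase space by small steps. Each step is transferred, by a rotation in a direct sum, to a first-order system on a circle, whose eigenvalues are counted by Floquet theory. The ingredients have known origins. The factorization $e^2(\tau-f)$ is the usual normal form for real principal type, and the rotation is modelled on the cut-and-paste argument for the relative index theorem [GL83, Bu95].

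*Concerning Chapter 3.* For a mixed problem on a smooth domain in $\mathbb R^n$, let $M$ be the difference between its inverse and the Dirichlet inverse. Birman [B62] showed that $\mu_j(M)=O(j^{-2/(n-1)})$. Grubb found the leading term for smooth interfaces, first for principally Laplacian operators [G11], and then for variable coefficients when $n\ge3$ [G15, Th. 3.8]. Theorem 3.1 gives the analogue of (0.1). For Lipschitz interfaces, in all dimensions $n\ge2$, it implies
$$
\mu_j(M)=c(M)^{2/(n-1)}j^{-2/(n-1)}+O(j^{-3/(n-1)}). \tag{0.3}
$$

## 1. Preliminaries

Let $X$ be a closed Riemannian manifold of dimension $n\ge1$. We use parameters $0<h\le1$ and $\delta\ge h$, and write
$$
\mathcal N=h^{-n}\delta\ge1 .
$$
Operators, functions and sets may depend on $h$. Constants depend on $X$, on the fixed symbols and operators, and on the constants in the hypotheses. They do not otherwise depend on $h$, $\delta$ or the sets. We take $h$ below a fixed constant when convenient.

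For a Hermitian form or selfadjoint operator $A$, let $\nu(A)$ be the supremum of the dimensions of subspaces on which it is negative definite. We write $\nu(A|\mathcal H)$ when the form is restricted to $\mathcal H$. The number $\nu(A)$ is nonincreasing in $A$, and changes by at most $r$ under a perturbation of rank $r$. Moreover, $\nu(U^*AU)\le\nu(A)$ for every linear map $U$. We put $\operatorname{Re}T=(T+T^*)/2$.

The perimeter $\operatorname{Per}E$ is the total variation of $\nabla 1_E$. We use the coarea formula, the inequality $\operatorname{Per}(E\cap F)\le\operatorname{Per}E+\operatorname{Per}F$, and, in coordinate patches,
$$
\|1_E(\cdot+z)-1_E\|_{L_1}\le C|z|\operatorname{Per}E; \tag{1.1}
$$
see [AFP, Ch. 3].

Let $\Psi$ be the class of semiclassical $\psi$do's with local symbols $s+hs_h'$, where $s\in C_0^\infty(T^*X)$ and the $s'_h$ are uniformly smooth and rapidly decreasing in $\xi$. Kernels that are $O(h^\infty)$ with all derivatives are included. We call $s$ the principal symbol. Principal symbols multiply under composition and are conjugated under adjoints, and $s=0$ implies norm $O(h)$. The kernels satisfy
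$$
|k(x,y)|\le C_jh^{-n}(1+\operatorname{dist}(x,y)/h)^{-j}\quad\text{for all }j; \tag{1.2}
$$
see [Z12].

We also need the functional calculus of Strichartz ([St72], [T81, Ch. XII]). Let $Q\ge0$ be a classical elliptic selfadjoint $\psi$do of order $\mu>0$ with principal symbol $q$, and let $\phi\in C_0^\infty([0,\infty))$ be constant near $0$. Then $\phi(h^\mu Q)\in\Psi$, with principal symbol $\phi(q)$. If $\phi$ vanishes near $0$, then also $h^mP\phi(h^\mu Q)\in\Psi$ for every classical $P$ of order $m$.

Let $\mathcal A$ be the algebra of operators $T$ such that $T$ and $T^*$ are uniformly bounded on $L_1$. Equivalently, the kernel of $T$ is a measure whose total variation has marginals with uniformly bounded densities. These operators are bounded on every $L_p$. The algebra contains $\Psi$ and the multiplications by uniformly bounded functions. Let $\mathcal A_0$ be the two-sided ideal generated by $\Psi$.

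A *weight* is a measurable function $w$ with $0\le w\le C$ and $\int w\le C\delta$; the constant $h$ is an example. We put $\|u\|_w^2=\int w|u|^2$. An operator $K$ is *dominated* by $w$ if
$$
|(Ku,v)|\le\|u\|_w\|v\|_w .
$$
It is *negligible* if it is dominated by some weight, and $S\approx T$ means that $S-T$ is negligible. Finally, $K$ is *tame* if
$$
\|1_FK1_F\|_{\rm HS}^2\le Ch^{-n}(|F|+\delta)\quad\text{for all measurable }F .
$$

**Lemma 1.1.** *1° For $T\in\mathcal A$ and a weight $w$, there is a weight $w'$ with $\|Tu\|_w\le\|u\|_{w'}$. The negligible operators form a linear space, stable under adjoints and under left and right multiplication by $\mathcal A$.*

*2° Operators of norm $O(h)$ are negligible, and so are elements of $\mathcal A$ whose kernels have total mass $O(\delta)$. In particular, $[T,1_E]\approx0$ if $T\in\Psi$ and $h\operatorname{Per}E\le C\delta$.*

*3° The elements of $\mathcal A_0$ are tame.*

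*Proof.* Let $\mu$ be the total variation of the kernel of $T$. The Cauchy–Schwarz inequality gives
$$
\|Tu\|_w^2\le C\iint w(x)|u(y)|^2\,d\mu .
$$
So we can take for $w'$ a multiple of the $y$-marginal of $w(x)\mu$, and 1° follows. The same inequality shows that $T$ is dominated by the sum of the marginals of $\mu$, which is a weight when $\mu$ has mass $O(\delta)$. For the commutator the mass is estimated by (1.1) and (1.2). Lastly, an element of $\mathcal A_0$ maps $L_2$ to $L_\infty$ with norm $O(h^{-n/2})$, so its kernel satisfies $\int|k(x,y)|^2dy\le Ch^{-n}$. $\square$

**Lemma 1.2.** *Let $K$ be negligible and tame, and let $\varepsilon>0$. Then $K=K'+K''$, where $K'$ is dominated by a weight $\le\varepsilon$ and $\operatorname{rank}K''\le C_\varepsilon\mathcal N$. If $K$ is selfadjoint, both terms can be taken selfadjoint.*

*Proof.* We may assume $\varepsilon<1$. Let $w$ dominate $K$, and put $F=\{w>\varepsilon^2\}$. Then $|F|\le C_\varepsilon\delta$, so
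$$
w_0=\varepsilon1_F+\varepsilon^{-1}w1_{F^c}
$$
is a weight $\le\varepsilon$. Split $K$ into four blocks according to $F$ and $F^c$. The three blocks other than $1_FK1_F$ are dominated by $Cw_0$, with $C$ independent of $\varepsilon$. For the off-diagonal ones this follows from
$$
\|u\|_{w1_F}\|v\|_{w1_{F^c}}=\|u\|_{\varepsilon w1_F}\|v\|_{\varepsilon^{-1}w1_{F^c}}.
$$
By tameness, $1_FK1_F$ has at most $C_\varepsilon\mathcal N$ singular values above $\varepsilon$. Removing them leaves an operator dominated by $\varepsilon1_F$. Now replace $\varepsilon$ by $\varepsilon/C$, and take real parts if $K=K^*$. $\square$

**Lemma 1.3.** *Let $\Omega\subset X$ be open and $\delta=h+|\Omega_h|$. There are a set $E\subset\Omega$ and a function $\psi\in C_0^\infty(\Omega)$, $0\le\psi\le1$, such that*
$$
h\operatorname{Per}E\le2\delta,\qquad|\Omega\setminus E|\le\delta,\qquad1_\Omega\approx\psi\approx1_E .
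$$
*Moreover, if $P$ is a classical $\psi$do of order $m>0$ and $T\in\Psi$, then $h^mPT$ and $h^mP\psi T$ belong to $\mathcal A_0$, and*
$$
h^mP\psi T\approx h^mPT1_E. \tag{1.3}
$$

*Proof.* Let $d_\Omega$ be the distance to $X\setminus\Omega$. By the coarea formula, there is $s\in(h/2,h)$ such that $E=\{d_\Omega>s\}$ has perimeter at most $2|\Omega_h|/h$. Mollifying the indicator of $\{d_\Omega>h/4\}$ gives $\psi$ with $\psi=1$ on $E$ and $|\nabla^j\psi|\le C_jh^{-j}$. The functions $1_\Omega-1_E$, $\psi-1_E$ and $h^j\nabla^j\psi$, $j\ge1$, are bounded by multiples of the weight $1_{\Omega_h}$.

Let $\Xi=(1-h^2\Delta)^k$ with $2k>m$. The operator $h^mP\Xi^{-1}$ is $O(h^m)$ in the symbol class $S^m_{1,0}$, and $O(h^{m-2k})$ in $S^{m-2k}_{1,0}$. Its dyadic piece at $|\xi|\sim2^j$ therefore has $\mathcal A$-norm at most $C(2^jh)^m(1+2^jh)^{-2k}$. Summation gives $h^mP\Xi^{-1}\in\mathcal A$.

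By the Leibniz rule, $\Xi\psi T-\psi\Xi T$ is a finite sum of terms $\psi_\alpha T_\alpha$, with $T_\alpha\in\Psi$ and $|\psi_\alpha|\le C1_{\Omega_h}$. Since $\Xi T\in\Psi$, we get $\Xi\psi T\in\mathcal A_0$ and $\Xi\psi T\approx\Xi T1_E$. Multiplication by $h^mP\Xi^{-1}$ completes the proof. $\square$

## 2. Spectral results for Dirichlet realizations on open sets

### 2.1 Dirichlet realizations

Functions on $\Omega$ are extended by zero to $X$.

**Assumption 2.1.** *$P$ is a classical elliptic $\psi$do of order $m>0$ on $X$, with principal symbol $p$, and $\Omega\subset X$ is open and nonempty. $P_{\rm Dir}$ is a closed operator in $L_2(\Omega)$ acting as $u\mapsto(Pu)|_\Omega$. Its domain satisfies $C_0^\infty(\Omega)\subset D(P_{\rm Dir})\subset H^{m/2}(X)$, and*
$$
\|u\|_{H^{m/2}}^2\le C_0(\|P_{\rm Dir}u\|+\|u\|)\|u\|,\qquad u\in D(P_{\rm Dir}). \tag{2.1}
$$

The domain is then compactly embedded in $L_2(\Omega)$. So the singular values form a sequence $s_1\le s_2\le\dots\to\infty$.

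**Lemma 2.2.** *Assumption 2.1 holds in the following cases.*

*1° $\operatorname{Re}p>0$, $\Omega$ is arbitrary, and $P_{\rm Dir}$ is the variational realization on a closed subspace of $H^{m/2}(X)$ that contains $C_0^\infty(\Omega)$ and whose elements vanish a.e. outside $\Omega$. Here $C_0$ depends only on $P$.*

*2° $\Omega$ is smooth, $P$ has order $2a$ and has type and factorization index $a$, and $P_{\rm Dir}$ is the realization of* [G15, (2.1)].

*Proof.* Case 1° is Gårding's inequality.

For 2° we use the following facts from [G15a, Th. 1.3, Th. 4.4], also recalled in [G15]. There is an operator $\Lambda_+^{(a)}$ mapping the supported Sobolev space $\dot H^s(\overline\Omega)$ isomorphically onto $\dot H^{s-a}(\overline\Omega)$ for all $s$. The domain consists of the $u$ for which $z=\Lambda_+^{(a)}u$ is the zero extension of an element of $H^a(\Omega)$. With the corresponding norm on the domain, $P_{\rm Dir}$ is a bounded Fredholm operator.

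It follows that $\|z\|_{H^a(\Omega)}\le C(\|P_{\rm Dir}u\|+\|u\|)$, and that $P_{\rm Dir}$ is closed. By duality,
$$
\|u\|_{H^a}^2\le C\|z\|^2\le C\|z\|_{H^a(\Omega)}\|z\|_{\dot H^{-a}(\overline\Omega)}\le C(\|P_{\rm Dir}u\|+\|u\|)\|u\|.\qquad\square
$$

### 2.2 A first-order model

We work on $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, with $x=(t,x')$ and $\xi=(\tau,\xi')$. Let
$$
\operatorname{Op}(s)e^{ik\cdot x}=s(x,hk)e^{ik\cdot x},\qquad D_h=-ih\partial_t .
$$
Let $E\subset\mathbb T^n$ satisfy $h\operatorname{Per}E\le C\delta$.

For a fixed $\rho$, let $\Pi$ be the projection in $L_2(\mathbb T^{n-1})$ onto the frequencies $|hk'|\le\rho$. Its rank is $d=O(h^{1-n})$. Let $\mathcal H$ be the span of the $e^{ik\cdot x}$ with $|hk'|\le\rho$ and $|k_1|\le k_0$. The integer $k_0$ is always taken sufficiently large for the given $h$ and the finitely many operators under consideration. No constant depends on it.

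**Lemma 2.3.** *If $Y(t)$ is a bounded measurable family of selfadjoint operators in $L_2(\mathbb T^{n-1})$, then*
$$
\nu((D_h+Y)|\mathcal H)=dk_0-\frac1{2\pi h}\int_0^{2\pi}\operatorname{Tr}\Pi Y(t)\Pi\,dt+O(d), \tag{2.2}
$$
*with an absolute constant. In particular, adding or subtracting a weight changes this number by $O(\mathcal N)$.*

*Proof.* Replace $Y$ by the Hermitian $d\times d$ matrix function $h^{-1}\Pi Y\Pi$. For $0\le s\le1$, the operator $B_s=-i\partial_t+sY$ in $L_2(\mathbb T;\mathbb C^d)$ has compact resolvent. Label its eigenvalues as a nondecreasing sequence $\mu_j(s)$, $j\in\mathbb Z$, continuous in $s$, with $\mu_1(0)=\dots=\mu_d(0)=0$.

Let $M_s$ be the unitary monodromy matrix of the equation $u'=-isYu$. A real number $\mu$ is an eigenvalue of $B_s$ exactly when $e^{-2\pi i\mu}$ is an eigenvalue of $M_s$, and the multiplicities agree. Hence $\mu_{j+d}=\mu_j+1$. Since $\det M_s=\exp(-is\int\operatorname{Tr}Y)$, continuity in $s$ gives
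$$
\mu_1(s)+\dots+\mu_d(s)=s\,d\,y,\qquad y=\frac1{2\pi d}\int_0^{2\pi}\operatorname{Tr}Y\,dt .
$$
Therefore $|\mu_j(1)-\mu_j(0)-y|\le1$ for all $j$.

Let $\Pi_0$ be the projection onto $\mathcal H$. As $k_0\to\infty$, we have $\Pi_0Y\Pi_0\to Y$ strongly, and $(B_0-i)^{-1}$ is compact. Thus $-i\partial_t+s\Pi_0Y\Pi_0\to B_s$ in the norm resolvent sense, uniformly in $s$. The eigenvalues, labelled by continuity from $s=0$, converge to the $\mu_j(s)$.

The approximating operators are reduced by $\mathcal H$ and are independent of $s$ on $\mathcal H^\perp$. So the left side of (2.2) equals $dk_0+j_*$, where $j_*$ is the label of the last negative eigenvalue at $s=1$. For large $k_0$ we have $j_*=-dy+O(d)$, which proves (2.2).

For a weight $w$, $\int\operatorname{Tr}\Pi w(t,\cdot)\Pi\,dt=(2\pi)^{1-n}d\int w\,dx$. This gives the last assertion. $\square$

We also need perturbations that are cut off in $\tau$. Let $f,b\in C_0^\infty(\mathbb T^n\times\mathbb R^{n-1})$ be real, with $|\xi'|<\rho$ on $\operatorname{supp}b$. Take smooth functions $\eta(\tau),\sigma(\tau)\ge0$ with $\eta^2+\sigma^2=1$, where $\eta$ has compact support and equals $1$ on $[-R,R]$. Define
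$$
B=D_h-\operatorname{Re}\operatorname{Op}(f),\qquad Y_1=\operatorname{Re}(1_E\operatorname{Op}(b)),\qquad B'=B-\eta(D_h)Y_1\eta(D_h). \tag{2.3}
$$

**Lemma 2.4.** *If $R$ is sufficiently large, depending only on $f$ and $b$, then for every selfadjoint $K\approx0$,*
$$
\nu((B'+K)|\mathcal H)-\nu(B|\mathcal H)=(2\pi h)^{-n}\int_E\int b\,d\xi'dx+O(\mathcal N). \tag{2.4}
$$

*Proof.* Put $Y=-\operatorname{Re}\operatorname{Op}(f)-Y_1$, and fix a constant $\kappa\ge1$ bounding $\|Y\|$ and $\|Y_1\|$. Both operators belong to $\mathcal A$ and act for each fixed $t$.

If $\phi\in\mathbb C+H^2(\mathbb R)$, then $\phi(D_h)$ is convolution in $t$ with a measure of bounded mass and first absolute moment $O(h)$. It belongs to $\mathcal A$. Its commutator with $1_E$ is negligible by (1.1), and its commutators with $\operatorname{Op}(f)$ and $\operatorname{Op}(b)$ have norm $O(h)$. Thus it commutes with $Y$ and $Y_1$ modulo negligible operators. Writing $\phi$ for $\phi(D_h)$, we obtain
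$$
B'\approx D_h+Y+\sigma Y_1\sigma .
$$

Let $e_\pm=1\pm\kappa\sigma^2/\tau$. For large $R$ we have $|e_\pm-1|\le\frac12$, and $e_\pm$ and $e_\pm^{-1}$ belong to $1+H^2(\mathbb R)$. We can write $e_\pm^2=1+\sigma^2r_\pm$, with $r_\pm\in H^2(\mathbb R)$ and $|r_\pm|\le C\kappa/R$. Then
$$
e_\pm(D_h+Y)e_\pm\approx D_h+Y\pm2\kappa\sigma^2+\sigma Z_\pm\sigma,\qquad Z_\pm=\kappa^2\sigma^2/\tau+\operatorname{Re}(r_\pm Y).
$$
Here $\|Z_\pm\|\le C\kappa^2/R\le\kappa$ for large $R$. Since $\|Y_1\|\le\kappa$ and $e_\pm^{-1}\in\mathcal A$, Lemma 1.1 provides a weight $w$ such that
$$
e_-(D_h+Y-w)e_-\le B'+K\le e_+(D_h+Y+w)e_+ .
$$
The operators $e_\pm$ map $\mathcal H$ bijectively onto itself, so Lemma 2.3 applies to both bounds. Finally,
$$
\frac1{2\pi h}\int\operatorname{Tr}\Pi Y_1\Pi\,dt=\frac1{(2\pi)^nh}\sum_{k'}\int_Eb(x,hk')\,dx .
$$
This Riemann sum equals the main term of (2.4), up to $O(h^{1-n})$. $\square$

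### 2.3 Operators truncated to sets of finite perimeter

A real function $g\in C_0^\infty(T^*X)$ is called *regular* if $d_\xi g\ne0$ wherever $g=1$. We put
$$
V_E(g)=\operatorname{vol}\{(x,\xi)\mid x\in E,\ g(x,\xi)>1\}.
$$
For the next two lemmas $X=\mathbb T^n$, and we write
$$
a=1-g,\qquad G=\operatorname{Re}\operatorname{Op}(g),\qquad A_E(g)=1-1_EG1_E .
$$

A *box* for $a$ is a bounded open set $\{(x,\xi')\in O,\ \tau\in I\}$, after a permutation and reflection of the coordinates, with the following properties. The set $I$ is an interval, $\partial_\tau a>0$ on the closure of the box, and over $\overline O$ the function $a$ is negative at the left end of $I$ and positive at the right end. If $g$ is regular, every zero of $a$ lies in a box. In a box,
$$
a=e^2\beta,\qquad\beta=\tau-f(x,\xi'), \tag{2.5}
$$
where $e>0$ and $f$ are smooth and $f$ takes its values in $I$. We extend $f$ to a real function in $C_0^\infty(\mathbb T^n\times\mathbb R^{n-1})$.

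**Lemma 2.5.** *For regular $g$ there is $\varepsilon_0\in(0,1)$, depending only on $g$, such that for every weight $w\le\varepsilon_0$,*
$$
\nu(A_E(g)-w)-\nu(A_E(g)+w)=O(\mathcal N). \tag{2.6}
$$

*Proof.* Choose $\chi_1,\dots,\chi_J\in C_0^\infty$, each supported in a box, with sum $1$ near the zeros of $a$. Let $e_j,\beta_j,B_j,\mathcal H_j$ be the corresponding objects from (2.5) and Section 2.2. Put $q=(1-\sum\chi_j)/a$, so that $q-1\in C_0^\infty$. Fix $\varepsilon_0<1$ with $8\varepsilon_0\|\operatorname{Op}(q)\|\le1$ for all $h$.

The operator $K_0=1_{E^c}G1_E$ is negligible and tame. Split it as $K_0'+K_0''$ by Lemma 1.2, with $\varepsilon=\varepsilon_0$. Enlarging $w$, we may assume that $h\le w\le\varepsilon_0$ and that $w$ dominates $K_0'$.

The left side of (2.6) is the number of eigenvalues of $w^{-1/2}A_E(g)w^{-1/2}$ in $[-1,1)$. The eigenvectors belong to $L_2(E)$, since the operator is multiplication by $1/w>1$ on $L_2(E^c)$. Let $\mathcal L$ be their span multiplied by $w^{-1/2}$. For $u\in\mathcal L$ we have $\|A_E(g)u\|_{1/w}\le\|u\|_w$ and $(1-G)u=A_E(g)u-K_0u$. Hence
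$$
\|(1-G)u\|_{1/w}\le2\|u\|_w\quad\text{for }u\in\mathcal L\cap\ker K_0''. \tag{2.7}
$$

Let $Z$ be a smooth compactly supported Fourier multiplier equal to $1$ near the $\xi$-supports of the $\chi_j$. Choose $\rho$ so that its range lies in every $\mathcal H_j$, and put $v_j=Z\operatorname{Op}(\chi_j)u$. The symbolic calculus gives
$$
u=\operatorname{Op}(q)(1-G)u+\sum_jv_j+O(h)u,\qquad B_jv_j=\operatorname{Op}(\chi_j/e_j^2)(1-G)u+O(h)u. \tag{2.8}
$$
Note that $h^{1/2}\|u\|\le\|u\|_w$. By (2.7), (2.8) and Lemma 1.1 1°, there is a weight $w'\ge w$, independent of $u$, such that
$$
|(B_jv_j,z)|\le\|u\|_w\|z\|_{w'}\quad\text{for }z\in\mathcal H_j .
$$

Diagonalize the form $B_j$ on $\mathcal H_j$ with respect to the scalar product of $\|\cdot\|_{w'}$. By Lemma 2.3, applied with the weight $4Jw'$, only $O(\mathcal N)$ eigenvalues lie in $[-4J,4J)$. If $v_j$ is orthogonal to the corresponding eigenvectors, the last inequality gives $4J\|v_j\|_{w'}\le\|u\|_w$.

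Thus, after imposing $O(\mathcal N)$ linear conditions on $u\in\mathcal L$, we have both (2.7) and $\sum\|v_j\|_w\le\frac14\|u\|_w$. Since $w\le\varepsilon_0$, (2.7) also gives
$$
\|\operatorname{Op}(q)(1-G)u\|_w\le2\varepsilon_0\|\operatorname{Op}(q)\|\,\|u\|_w\le\tfrac14\|u\|_w .
$$
The first identity in (2.8) now yields $\|u\|_w\le(\frac12+Ch^{1/2})\|u\|_w$, so $u=0$ when $h$ is small. Therefore $\dim\mathcal L=O(\mathcal N)$. $\square$

We next show that the remainder
$$
r_h(g)=\nu(A_E(g))-(2\pi h)^{-n}V_E(g)
$$
is invariant under deformation, up to $O(\mathcal N)$.

**Lemma 2.6.** *If $g_s$, $0\le s\le1$, is a smooth family of regular symbols with supports in a fixed compact set, then $r_h(g_1)-r_h(g_0)=O(\mathcal N)$.*

*Proof.* By connectedness, it suffices to compare a regular $g$ with a sufficiently $C^1$-close $g'$. Cover the compact set by finitely many boxes for $a$ and open sets on whose closures $a\ne0$. These properties persist under $C^1$-small changes. By a partition of unity, we may assume that $a'=1-g'$ differs from $a$ only on a compact subset of one of these sets.

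*Step 1: an identity between symbols.* In the case of a box, let $f$ and $f+b$ be the zeros in $\tau$ of $a$ and $a'$. Then $b\in C_0^\infty(O)$, and
$$
V_E(g')-V_E(g)=\int_E\int b\,d\xi'dx. \tag{2.9}
$$
In the other case take $f=b=0$; then (2.9) still holds. Define $B,B'$ by (2.3), with $R$ as in Lemma 2.4 and so large that $I\subset[-R,R]$. Put $\beta=\tau-f$ and $\beta'=\beta-\eta^2b$. We claim that there is a real invertible matrix function $\mathbf u$, with $\mathbf u-1\in C_0^\infty$, such that
$$
\mathbf u^T\begin{pmatrix}a'&0\\0&\beta\end{pmatrix}\mathbf u=\begin{pmatrix}a&0\\0&\beta'\end{pmatrix}. \tag{2.10}
$$

Write $\sim$ for congruence by such matrices. We may always multiply a diagonal entry by a positive smooth function that equals $1$ outside a compact set. This settles the case without a box.

In the case of a box, modify $e$ outside a neighborhood $\mathcal O$ of $\operatorname{supp}(a'-a)$ so that $e>0$ and $e-1\in C_0^\infty$. Put $\beta''=\beta+(a'-a)/e^2$. On $\mathcal O$ we have $a/e^2=\beta$ and $a'/e^2=\beta''$. Take $\vartheta\in C_0^\infty(\mathcal O)$ equal to $\pi/2$ on $\operatorname{supp}(a'-a)$. Rotation by the angle $\vartheta$ gives
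$$
\operatorname{diag}(a'/e^2,\beta)\sim\operatorname{diag}(a/e^2,\beta'').
$$
Indeed, it interchanges the entries on $\operatorname{supp}(a'-a)$, the matrix is scalar on the rest of $\mathcal O$, and nothing changes outside $\mathcal O$.

In the box, $\beta''$ is a positive smooth multiple of $\beta'=\tau-f-b$. For $(x,\xi')\in O$ and $\tau\notin I$, the two functions are nonzero and have the same sign. Outside a compact subset of $O\times\mathbb R$ they coincide. So $\beta''$ may be replaced by $\beta'$, and (2.10) follows.

*Step 2: quantization.* Choose a smooth compactly supported Fourier multiplier $Z$ equal to $1$ near the $\xi$-support of $\mathbf u-1$, and choose $\rho$ so that its range lies in $\mathcal H$. Put
$$
T=Z\operatorname{Op}(\mathbf u-1),\qquad U=1+T1_E,\qquad\mathbf A'=A_E(g')\oplus B,\qquad\mathbf A=A_E(g)\oplus B'.
$$
Then $U$ maps $L_2\oplus\mathcal H$ into itself. Let $\mathbf a'$ and $\mathbf a$ be the diagonal matrices on the left and right of (2.10). Since $1_E$ commutes with $\Psi$ and with $\eta(D_h)$ modulo negligible operators,
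$$
\mathbf A'T1_E\approx\operatorname{Op}(\mathbf a'(\mathbf u-1))1_E,\qquad\mathbf A-\mathbf A'\approx\operatorname{Op}(\mathbf a-\mathbf a')1_E .
$$
Expanding the product, we find
$$
U^*\mathbf A'U\approx\mathbf A'+\operatorname{Op}(\mathbf u^T\mathbf a'\mathbf u-\mathbf a')1_E\approx\mathbf A .
$$

Thus $K=U^*\mathbf A'U-\mathbf A$ has negligible entries. The entry $K_{11}$ belongs to $\mathcal A_0$, so Lemma 1.2 applies to it. For the off-diagonal entries we use
$$
2|(K_{12}v,u)|\le\varepsilon\|u\|_w^2+\varepsilon^{-1}\|v\|_w^2 .
$$
It follows that, up to rank $O(\mathcal N)$, $K\le w_1\oplus w_2$ for weights $w_1,w_2$, where $w_1$ is small enough for Lemma 2.5. Consequently,
$$
\nu(A_E(g)+w_1)+\nu((B'+w_2)|\mathcal H)\le\nu(A_E(g'))+\nu(B|\mathcal H)+C\mathcal N .
$$
By Lemmas 2.4 and 2.5 and (2.9), this says that $r_h(g)\le r_h(g')+C\mathcal N$.

For the opposite inequality, repeat the argument with $\mathbf u^{-1}$, interchanging $\mathbf A$ and $\mathbf A'$. The required relation $\mathbf AT1_E\approx\operatorname{Op}(\mathbf a(\mathbf u^{-1}-1))1_E$, now with $T=Z\operatorname{Op}(\mathbf u^{-1}-1)$, holds because $B'-B\approx-\operatorname{Op}(\eta^2b)1_E$. $\square$

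We return to a general manifold $X$.

**Theorem 2.7.** *Let $G\in\Psi$ be selfadjoint with regular principal symbol $g$, and let $E\subset X$ satisfy $h\operatorname{Per}E\le C\delta$. If $S$ is a tame selfadjoint operator with $S\approx1_EG1_E$, then*
$$
\nu(1-S)=(2\pi h)^{-n}V_E(g)+O(h^{-n}\delta). \tag{2.11}
$$

*Proof.* We first show on the torus that
$$
|r_h(g)|\le Ch^{1-n}(1+\operatorname{Per}E). \tag{2.12}
$$
The symbols $g(x,s\xi)$, $1\le s\le2$, are regular, and $r_h(g(x,2\xi))=r_{2h}(g)$. Lemma 2.6, with $\delta=h(1+\operatorname{Per}E)$, therefore gives
$$
|r_h(g)-r_{2h}(g)|\le Ch^{1-n}(1+\operatorname{Per}E)
$$
for $h\le h_0$. For $h_0\le h\le2h_0$ the remainder is bounded, since $\nu(A_E(g))\le\|G\|_{\rm HS}^2$. When $n\ge2$, summation of a geometric series gives (2.12).

When $n=1$ we add a variable. Take $\chi_0\in C_0^\infty(\mathbb R)$ with $0\le\chi_0\le1$, equal to $1$ precisely on $[-1,1]$, and with $\chi_0'\ne0$ where $0<\chi_0<1$. Obtain $\chi_l$ from $\chi_0$ by inserting at the origin an interval $[0,l]$ on which the value is $1$. Then $g\otimes\chi_l$ is regular on $T^*\mathbb T^2$. Let $k=\lceil1/h\rceil$. Separation of variables on $E\times\mathbb T$ gives
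$$
r_h(g\otimes\chi_{hk})-r_h(g\otimes\chi_0)=k\,r_h(g).
$$
Since $\chi_{hk}=\chi_1+O(h)$, Lemma 2.5 and the two-dimensional case show that the left side is $O(h^{-1}(1+\operatorname{Per}E))$. Division by $k$ proves (2.12).

For general $X$, fix a finite partition into sets $X_i$ of finite perimeter, each relatively compact in a coordinate ball. Identify these balls with balls in $\mathbb T^n$, and put $E_i=E\cap X_i$. Let $\varkappa_i$ be a smooth map from $\mathbb T^n$ into the ball that is the identity near $\overline X_i$. Then $g_i(x,\xi)=g(\varkappa_i(x),\xi)$ is regular. Put $G_i=\operatorname{Re}\operatorname{Op}(g_i)$.

Under the unitary identification of the $L_2$-spaces, $1_{E_i}G1_{E_i}=1_{E_i}G_i1_{E_i}+O(h)$. Moreover, $1_{E_i}G1_{E_j}\approx0$ for $i\ne j$. So $S-\sum_i1_{E_i}G_i1_{E_i}$ is negligible and tame. By Lemma 1.2, up to rank $O(\mathcal N)$, $1-S$ lies between the two operators
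$$
1-\sum_i1_{E_i}G_i1_{E_i}\pm w ,
$$
where the weight $w$ is small enough for Lemma 2.5 to apply to each $g_i$. These operators are orthogonal sums of the $A_{E_i}(g_i)\pm w$ on $L_2(E_i)$ and a positive operator on $L_2(X\setminus E)$. Now (2.11) follows from (2.6) and (2.12). $\square$

### 2.4 Spectral asymptotics

**Theorem 2.8.** *Let Assumption 2.1 hold, and put*
$$
N(\lambda)=\#\{j\mid s_j(P_{\rm Dir})<\lambda^m\},\qquad c(P,\Omega)=\frac1{n(2\pi)^n}\int_\Omega\int_{|\xi|=1}|p(x,\xi)|^{-n/m}\,d\omega(\xi)\,dx .
$$
*Then*
$$
|N(\lambda)-c(P,\Omega)\lambda^n|\le C\big(\lambda^n|\Omega_{1/\lambda}|+\lambda^{n-1}\big),\qquad\lambda\ge1, \tag{2.13}
$$
*where $C$ depends only on $X$, $P$ and $C_0$. In particular, if $|\Omega_s|=O(s^\theta)$ for some $0<\theta\le1$, then*
$$
s_j(P_{\rm Dir})=c(P,\Omega)^{-m/n}j^{m/n}+O(j^{(m-\theta)/n}). \tag{2.14}
$$
*Lipschitz domains have $\theta=1$.*

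*Proof.* By monotonicity of $N$ we may assume that $h=1/\lambda$ is small. Take $\delta,E,\psi$ from Lemma 1.3, and put $P_h=h^mP$ and $Q_h=P_h^*P_h$. By the minimax principle, $N(\lambda)$ is the index $\nu$ of the form $\|h^mP_{\rm Dir}u\|^2-\|u\|^2$. The cutoff functions below take values in $[0,1]$, and as operators they are evaluated at $Q_h$.

Call $\gamma\in C_0^\infty([0,\infty))$ *admissible* if it is constant near $0$, and $1-\gamma(t)$ has the sign of $t-1$ and equals $t-1$ near $t=1$. Then $\gamma(|p|^2)$ is regular and exceeds $1$ exactly where $|p|<1$. Since $|\Omega\setminus E|\le\delta$, Theorem 2.7 gives
$$
\nu(1-S)=c(P,\Omega)\lambda^n+O(\mathcal N) \tag{2.15}
$$
whenever $S\in\mathcal A_0$ is selfadjoint and $S\approx1_E\gamma(Q_h)1_E$. We bound $N(\lambda)$ from both sides by such numbers.

*Lower bound.* Take $\chi\in C_0^\infty$ equal to $1$ on $[0,2]$. Take a smooth $\phi\ge0$ supported in $[0,\frac12]$, such that $t+\phi(t)$ is constant near $0$ and less than $1$ on $[0,\frac12]$. For $u\in L_2(X)$ put $v=\psi\chi1_Eu\in C_0^\infty(\Omega)$, and define $S$ by
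$$
((1-S)u,u)=\|P_hv\|^2-\|v\|^2+\big(\|u\|^2-\|\chi1_Eu\|^2\big)+(\phi(Q_h)1_Eu,1_Eu).
$$
This is at least $\|h^mP_{\rm Dir}v\|^2-\|v\|^2$, so $\nu(1-S)\le N(\lambda)$.

We have $\phi(Q_h)\in\mathcal A_0$, because $\phi(Q_h)+Q_h\chi^2\in\Psi$ and Lemma 1.3 applies to $P^*P$. By the same lemma, $S\in\mathcal A_0$ and $S\approx1_E\gamma(Q_h)1_E$, where
$$
1-\gamma=(t-1)\chi^2+1-\chi^2+\phi .
$$
This $\gamma$ is admissible.

*Upper bound.* For $v\in D(P_{\rm Dir})$, (2.1) implies
$$
(Q_h^{1/2}v,v)\le C\big(\|h^mP_{\rm Dir}v\|^2+\|v\|^2\big).
$$
If $\zeta\in C_0^\infty$ equals $1$ on $[0,R]$, then $Q_h^{1/2}\ge R^{1/2}(1-\zeta^2)$. Fixing $R\ge2$ sufficiently large, we obtain
$$
\tfrac12\|h^mP_{\rm Dir}v\|^2\ge2\|v\|^2-C_1\|\zeta v\|^2. \tag{2.16}
$$
Take $\chi\in C_0^\infty$ equal to $1$ on $\operatorname{supp}\zeta$, and take $\chi_0$ supported in $[0,\frac14]$ and equal to $1$ near $0$. Put $\chi_1=\chi-\chi_0$ and $T=P_h\chi_1\in\Psi$. For $u\in D(P_{\rm Dir})$ define
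$$
f=h^mP_{\rm Dir}u,\qquad u_1=\psi\chi u,\qquad v=u-u_1,\qquad z=\psi Tu .
$$
Both $u_1$ and $z$ belong to $C_0^\infty(\Omega)$. Hence $v\in D(P_{\rm Dir})$, and
$$
\|f\|^2=2\operatorname{Re}(u,P_h^*z)-\|z\|^2+\|f-z\|^2,
$$
$$
\|f-z\|^2\ge\tfrac12\|h^mP_{\rm Dir}v\|^2-\|P_hu_1-z\|^2_{L_2(X)} .
$$
We insert (2.16) and subtract the nonnegative term $((\frac14-Q_h)\chi_0^2u,u)$. This gives $\|f\|^2-\|u\|^2\ge((1-S)u,u)$, where $S=1_\Omega S1_\Omega$ is defined by the following formula for $u\in L_2(\Omega)$:
$$
\begin{aligned}
((1-S)u,u)={}&2\operatorname{Re}(u,P_h^*z)-\|z\|^2+2\|v\|^2-\|u\|^2-C_1\|\zeta v\|^2\\
&-\|P_hu_1-z\|^2-((\tfrac14-Q_h)\chi_0^2u,u).
\end{aligned}
$$
Thus $N(\lambda)\le\nu(1-S)$. By Lemma 1.3, $S\in\mathcal A_0$ and
$$
P_h^*\psi T\approx Q_h\chi_11_E,\qquad P_h\psi\chi-\psi T\approx P_h\chi_01_E,\qquad\zeta(1-\psi\chi)1_\Omega\approx0 .
$$
It follows that $S\approx1_E\gamma(Q_h)1_E$, with
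$$
1-\gamma=(2\chi_1-\chi_1^2)t+2(1-\chi)^2-1-\tfrac14\chi_0^2 .
$$
This function is constant near $0$, negative on $[0,\frac14]$, and equal to $t-1$ on $[\frac14,R]$. For $t\ge R$ it equals $(1-y)t+2y-1\ge1$, where $y=(1-\chi)^2$, and it equals $1$ for large $t$. So $\gamma$ is admissible.

Now (2.15) gives (2.13), and (2.14) follows by inversion. $\square$

For a selfadjoint realization as in Lemma 2.2 1°, the $s_j$ agree with the eigenvalues apart from finitely many. Theorem 2.8 then applies to the eigenvalues.

**Corollary 2.9.** *Let $a>0$, and let $\Omega\subset\mathbb R^n$ be open with finite measure. Let $N_\Omega(\lambda)$ count the eigenvalues less than $\lambda^{2a}$ of the Friedrichs realization of $(-\Delta)^a$ from $C_0^\infty(\Omega)$. Then (0.2) holds for all $\lambda>0$. If $\Omega$ is convex, the remainder is at most $C_{n,a}|\partial\Omega|\lambda^{n-1}$.*

*Proof.* Cut off the kernel of $(-\Delta)^a$ smoothly between $|x-y|=2$ and $|x-y|=3$. This gives a classical operator on $\mathbb T^n$ with the same quadratic form on functions supported in the unit ball. Put $c=(2\pi)^{-n}\omega_n$. Theorem 2.8 and scaling show that for open sets $U$ in a ball of radius $L\ge1$,
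$$
\big|N_U(1)-c|U|\big|\le C(|U_1|+L^{n-1}). \tag{2.17}
$$

Let $\Omega$ be bounded and $R$ large. Take for $U$ the union of the $J\asymp(L/R)^n$ translates of $\Omega$ by $R\mathbb Z^n$ that lie in the ball. Off the diagonal the kernel is $O(|x-y|^{-n-2a})$. By Schur's test, the interaction between different translates has norm at most $\varepsilon=C|\Omega|R^{-n-2a}$. Hence
$$
JN_\Omega\big((1-\varepsilon)^{1/2a}\big)\le N_U(1)\le JN_\Omega\big((1+\varepsilon)^{1/2a}\big).
$$
Divide (2.17) by $J$, let $L\to\infty$, and then let $R\to\infty$. After scaling, this gives the upper bound in (0.2) for $N_\Omega(\lambda)$ and the lower bound for $N_\Omega(\lambda+0)$. Since $|\Omega_s|$ is continuous in $s>0$, approximating $\lambda$ from below gives (0.2).

For unbounded $\Omega$, put $\Omega^k=\Omega\cap\{|x|<k\}$. Then $N_{\Omega^k}(\lambda)\uparrow N_\Omega(\lambda)$ by the minimax principle, and
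$$
|(\Omega^k)_s|\le|\Omega_s|+|\Omega\cap\{|x|>k-s\}| .
$$
So (0.2) passes to the limit. For convex sets, $|\Omega_s|\le s|\partial\Omega|$. $\square$

**Remark 2.10.** Neither term in (2.13) can be improved.

For $a=1$ and $n\ge2$, consider a cube of side $\pi r/\lambda$. The Weyl term exceeds $N(\lambda)$ by
$$
2^{-n}\omega_nr^n-\#\{k\in\{1,2,\dots\}^n\mid|k|<r\}.
$$
This has a positive lower bound on compact subsets of $r>0$, equals $2^{-n}\omega_nr^n$ for $r\le1$, and is asymptotic to a positive multiple of $r^{n-1}$. It is therefore comparable to $\min(r^n,r^{n-1})$. By summation, the two sides of (0.2) are comparable for **all** $\lambda>0$ whenever $\Omega$ is a disjoint union of cubes.

For $0<a<1$ and smooth $\Omega$, the nonzero second term for eigenvalue sums found by Frank and Geisinger [FG16] excludes a remainder $o(\lambda^{n-1})$. Finally, for the Laplacian on $\Omega=X=S^n$, $N$ has jumps of size comparable to $\lambda^{n-1}$. So that term is needed in (2.13), and no two-term formula with a constant second coefficient can hold in this generality.

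## 3. Mixed problems for second-order symmetric strongly elliptic operators

### 3.1 The Krein term

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded and smooth, with boundary $\Sigma$ and trace operator $\gamma_0$. Consider the form
$$
\mathfrak a(u,v)=\int_\Omega\Big(\sum_{j,k}a_{jk}\partial_ku\,\partial_j\bar v+a_0u\bar v\Big)dx+\int_\Sigma\sigma\,\gamma_0u\,\gamma_0\bar v\,dx',
$$
with smooth real coefficients and $(a_{jk})$ symmetric and positive definite on $\overline\Omega$.

Let $\Sigma_+\subset\Sigma$ be open and nonempty. Let $\mathcal D$ be a closed subspace of $H^{1/2}(\Sigma)$ that contains $C_0^\infty(\Sigma_+)$ and whose elements vanish a.e. outside $\Sigma_+$. The form on $\mathcal V=\{u\in H^1(\Omega)\mid\gamma_0u\in\mathcal D\}$ defines the mixed realization $A_{\rm mix}$. The form on $H_0^1(\Omega)$ defines the Dirichlet realization $A_\gamma$. As in [G15], we assume that $A_{\rm mix}$ has a positive lower bound, and study
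$$
M=A_{\rm mix}^{-1}-A_\gamma^{-1}.
$$

Let $K_\gamma$ be the Poisson operator of the Dirichlet problem. Define $L$ and $P_1$ by
$$
(L\varphi,\varphi)=\mathfrak a(K_\gamma\varphi,K_\gamma\varphi),\qquad P_1=K_\gamma^*K_\gamma .
$$
By [G15, Sect. 3.2, 3.4], these are selfadjoint classical $\psi$do's on $\Sigma$ of orders $1$ and $-1$, and $P_1$ is positive and injective. Their principal symbols are
$$
\kappa_0=\big(\mathbf a(\vec n,\vec n)\,\mathbf a(\xi',\xi')-\mathbf a(\vec n,\xi')^2\big)^{1/2},\qquad r=\frac{\mathbf a(\vec n,\vec n)}{2\kappa_0},
$$
where $\mathbf a$ is the bilinear form with matrix $(a_{jk})$ and $\vec n$ is the unit normal.

The decomposition $\mathcal V=H_0^1(\Omega)\oplus K_\gamma\mathcal D$ is $\mathfrak a$-orthogonal. Hence
$$
(Mf,f)=\sup_{0\ne\varphi\in\mathcal D}\frac{|(f,K_\gamma\varphi)|^2}{(L\varphi,\varphi)} .
$$
So the positive eigenvalues $\mu_j(M)$ are the successive maxima of $(P_1\varphi,\varphi)/(L\varphi,\varphi)$ on $\mathcal D$. With $h=1/\lambda$, $L_h=hL$ and $R_h=h^{-1}P_1$, this means that
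$$
N_M(\lambda):=\#\{j\mid\mu_j(M)>\lambda^{-2}\}=\nu((L_h-R_h)|\mathcal D). \tag{3.1}
$$

### 3.2 Eigenvalue asymptotics for the Krein term

**Theorem 3.1.** *Put $c(M)=(2\pi)^{1-n}\operatorname{vol}\{(x',\xi')\in T^*\Sigma_+\mid\kappa_0<r\}$. If $n\ge3$, then*
$$
|N_M(\lambda)-c(M)\lambda^{n-1}|\le C\big(\lambda^{n-1}|(\Sigma_+)_{1/\lambda}|+\lambda^{n-2}\big),\qquad\lambda\ge1, \tag{3.2}
$$
*with $C$ independent of $\Sigma_+$. If $n=2$ and $\Sigma_+$ is a finite union of arcs, the left side is bounded. In particular, (0.3) holds for all $n\ge2$ when $\Sigma_+$ has Lipschitz boundary.*

*Proof.* We apply the preceding results on $X=\Sigma$, so that now $\mathcal N=h^{1-n}\delta$. Take $\delta,E,\psi$ from Lemma 1.3 for the set $\Sigma_+$. A fixed smoothing perturbation of finite rank makes $L\ge0$ and changes (3.1) by $O(1)$.

Choose $0<t_1<t_2$ such that $(t_1,t_2)$ contains the range of $(\kappa_0r)^{1/2}=(\mathbf a(\vec n,\vec n)/2)^{1/2}$. Let $\theta_\pm\ge0$ be smooth nondecreasing functions on $[0,\infty)$, constant near $0$ and near $\infty$, and equal to $t$ on $[t_1,2t_2]$. We require that $\theta_-\le t$ everywhere and $\theta_+\ge t$ on $[0,2t_2]$.

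The numbers $\kappa_0$ and $r$ lie on opposite sides of their geometric mean. So, for any choice of signs, $\theta_\pm(\kappa_0)-\theta_\pm(r)$ has the sign of $\kappa_0-r$ and equals it near its zeros. The functional calculus for $L$ and $P_1^{-1}$ shows that $\theta_\pm(L_h)$ and $\theta_\pm(R_h)$ belong to $\mathbb R+\Psi$.

*Lower bound.* Let $\chi=\chi(L_h)$ be a cutoff equal to $1$ on $[0,t_2]$. Let $\phi=\theta_+-t$ on $[0,t_1]$, and $\phi=0$ elsewhere. With $v=\psi\chi1_Eu\in\mathcal D$, define $S$ by
$$
((1-S)u,u)=((L_h-\theta_-(R_h))v,v)+\|u\|^2-\|\chi1_Eu\|^2+(\phi(L_h)1_Eu,1_Eu).
$$
This is at least $((L_h-R_h)v,v)$, so $\nu(1-S)$ is a lower bound for (3.1). As in Theorem 2.8, $S\in\mathcal A_0$ and $S\approx1_EG1_E$, where $G\in\Psi$ has principal symbol $g$ given by
$$
1-g=\chi(\kappa_0)^2(\kappa_0-\theta_-(r))+1-\chi(\kappa_0)^2+\phi(\kappa_0).
$$
This symbol is regular, and $g>1$ exactly where $\kappa_0<r$. Theorem 2.7 gives the lower bound.

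*Upper bound.* Here the singularity of $r$ at $\xi'=0$ needs separate treatment. Take smooth functions $\zeta_0,\zeta$ with values in $[0,1]$ that vanish for $t\le t_2$, with $\zeta_0=1$ for $t\ge2t_2$ and $\zeta=1$ on $\operatorname{supp}\zeta_0$. Evaluated at $R_h$, they belong to $\Psi$. We have
$$
L_h-R_h\ge H-R_h\zeta_0^2,\qquad H=\theta_-(L_h)-\theta_+(R_h)\in\kappa+\Psi, \tag{3.3}
$$
where $\kappa=\theta_-(\infty)-\theta_+(0)>0$.

On $L_2(\Sigma_+)$, let $J=1-1_{\Sigma_+}\zeta1_{\Sigma_+}$. Since $\zeta_0(1-\zeta)=0$,
$$
\zeta_0J=\zeta_0K_0,\qquad K_0=1_{\Sigma\setminus\Sigma_+}\zeta1_{\Sigma_+}\approx0 .
$$
Write $K_0=w^{1/2}K_1w^{1/2}$, with $w$ a positive weight and $\|K_1\|\le1$. We claim that, for a suitable such $w$, the operator $W=R_h^{1/2}\zeta_0w^{1/2}$ splits as
$$
W=W'+W'',\qquad\|W'\|\le1,\qquad\|W'\|_{\rm HS}^2+\operatorname{rank}W''\le C\mathcal N. \tag{3.4}
$$

Let $(\lambda_j,e_j)$ be the eigenvalues and normalized eigenfunctions of $P_1^{-1}$. Sobolev's inequality gives
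$$
\sum_{\lambda_j\le\mu}|\partial^\alpha e_j(x)|^2\le C\mu^{n-1+2|\alpha|}.
$$
For $n\ge3$, a dyadic summation yields
$$
\|W\|_{\rm HS}^2\le\int w\sum_{\lambda_j\le C/h}(h\lambda_j)^{-1}|e_j|^2\,dx'\le C\mathcal N .
$$
Removing the singular values above $1$ proves (3.4).

For $n=2$, let $\mathcal P$ be a finite set that contains the endpoints of the arcs and meets every component of $\Sigma$. By (1.2) we can take $w=C(1+\operatorname{dist}(x',\mathcal P)/h)^{-4}$. In $W^*u=w^{1/2}\zeta_0R_h^{1/2}u$, subtract from $\zeta_0R_h^{1/2}u$ its value at the nearest point of $\mathcal P$. This changes $W^*$ by rank at most $\#\mathcal P$. By the eigenfunction estimate with $|\alpha|=1$, the remaining operator has squared Hilbert–Schmidt norm at most
$$
Ch^{-3}\int w\operatorname{dist}(x',\mathcal P)^2\,dx'\le C .
$$
So (3.4) holds in this case too.

The operator $S_1=w^{1/2}K_1^*W'^*W'K_1w^{1/2}$ is dominated by $w$, and it is tame by (3.4). Define $S=1_{\Sigma_+}S1_{\Sigma_+}$ by
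$$
\kappa((1-S)u,u)=(HJu,Ju)-(S_1u,u)-\|\zeta u\|^2,\qquad u\in L_2(\Sigma_+).
$$
Then $S$ is tame and $S\approx1_EG1_E$, where now
$$
\kappa(1-g)=(1-\zeta(r))^2\big(\theta_-(\kappa_0)-\theta_+(r)\big)-\zeta(r)^2 .
$$
Again $g$ is regular, and $g>1$ exactly where $\kappa_0<r$.

Let $\mathcal L\subset L_2(\Sigma_+)$ be the intersection of the nonnegative spectral subspace of $1-S$ with the kernel of $W''K_1w^{1/2}$. Its codimension is at most $\nu(1-S)+C\mathcal N$. For $u\in\mathcal L$ we have $\|R_h^{1/2}\zeta_0Ju\|^2=(S_1u,u)$, and hence
$$
((H-R_h\zeta_0^2)Ju,Ju)\ge\|\zeta u\|^2. \tag{3.5}
$$
If $u\in\mathcal L$ and $Ju=0$, then (3.5) gives $\zeta u=0$, so $u=Ju=0$. Since $J$ is Fredholm of index zero, $J\mathcal L$ has the same codimension as $\mathcal L$. The form $H-R_h\zeta_0^2$ is nonnegative on $J\mathcal L$, so by (3.3),
$$
\nu((L_h-R_h)|\mathcal D)\le\nu(1-S)+C\mathcal N .
$$
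Theorem 2.7 gives the upper bound, and (0.3) follows by inversion. $\square$
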